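# A Poisson suspension of zero entropy which is a Gaussian automorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an ergodic infinite measure preserving transformation $T$ whose Poisson suspension has zero entropy and is isomorphic to a Gaussian automorphism. More precisely, the suspension is rigid, and it is isomorphic both to (a) the Gaussian suspension of the same $T$ and (b) the shift of a real stationary Gaussian process with singular spectral measure. This settles the problem of whether the Poisson and the Gaussian classes meet in zero entropy. We also obtain a continuum of pairwise non-isomorphic ergodic systems with one and the same zero entropy Poisson suspension.

## 0. Introduction

Two classical constructions turn an infinite measure preserving transformation $T$ of a space $(X,\mu)$ into a probability preserving one. The *Poisson suspension* $T^\bullet$ moves the points of a Poisson process of intensity $\mu$. The *Gaussian suspension* $G(U_T)$ moves the white noise on $(X,\mu)$. The two are always spectrally isomorphic, because both Koopman operators are the exponential of $U_T$ on the Fock space (see [Co–Si], [Ne], [Ro]). If $T$ is totally dissipative and $\mu$ is non-atomic then both are Bernoulli of infinite entropy, and so they are isomorphic by Ornstein's theorem [Or]. This leads to the following problem.

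*Can a non-trivial ergodic Poisson suspension of zero entropy be isomorphic to a Gaussian automorphism?*

The comparison of the two classes was taken up by Roy [Ro], and the known results in zero entropy separate them. No Gaussian–Kronecker automorphism is a factor of an ergodic Poisson suspension [Ro]. Parreau and Roy constructed prime Poisson suspensions [PaRo], whereas a Gaussian automorphism is never prime. Janvresse, Roy and de la Rue found suspensions that are disjoint from all standard Gaussian automorphisms [Ja–Ru]. As far as we know, even a non-trivial common factor of two zero entropy members of these classes has not been exhibited.

We show that the answer is affirmative.

— There is a rigid ergodic infinite measure preserving transformation $T$ such that $T^\bullet$ is isomorphic to $G(U_T)$ (Theorem 5.2). This automorphism is weakly mixing and rigid, and hence of zero entropy.

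— Moreover, $T^\bullet$ is isomorphic to the *standard* Gaussian automorphism $G_\sigma$, i.e. to the shift of a single real Gaussian process, where $\sigma$ is the maximal spectral type of $T$ (Theorem 6.2).

As consequences, we find in zero entropy two phenomena that are familiar from the Bernoulli case.

— The ergodic systems $(X,c\mu,T)$, $c>0$, are pairwise non-isomorphic, but their Poisson suspensions are all isomorphic. The same suspension also has a non-ergodic base (Corollary 5.3).

— The standard Gaussian automorphism $G_\sigma$ is isomorphic to its infinite Cartesian power (Theorem 6.2). This contrasts with the rigidity of the Gaussian structure in the class studied in [Le–Th].

Our construction shares a device with that of Danilenko [Da, Sections 4 and 5]. One chooses the offsets in a rank-one $(C,F)$-construction to be long, widely spaced arithmetic progressions. Prescribed times then become rigidity times, while other times move sets of finite measure away. The rigidity passes to the Poisson suspension and forces zero entropy. In [Da] this separates directions in $\mathbb Z^d$. Here we build a scale of transformations of spaces $Y_1,Y_2,\dots$ such that *the points of each $Y_k$ act on all the later systems*, as limits of powers.

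The base $T$ is an infinite restricted product of Gaussian automorphisms over this scale. Thus a Poisson particle consists of a "tail" and a mark, and the mark is a white noise over the first $l$ systems of the scale. The particles admit no equivariant enumeration (cf. [Me]). They do admit one that depends on a point $y\in Y_l$, and this is exactly the variable over which the marks are spread. Cutting and pasting the marks according to these enumerations splits off a Gaussian factor. We then show that such factors exhaust the suspension.

Several ingredients are borrowed. The $Y_k$ are variants of the Hajian–Kakutani example [HaKa], and the invariant functions on products that we use are of the kind studied in [AaNa]. Almost invariant Gaussian half-spaces come from [CoWe]. Infinite products similar to ours appear in [De–Zu] and [DaLe]. Exhausting a decreasing filtration by independent complements along a sparse subsequence is Vershik's idea [Ve].

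Section 1 fixes notation. The scale is built in Section 2 and the base $T$ in Section 3. In Section 4 we split off Gaussian factors from $T^\bullet$, and in Section 5 we show that they generate. Section 6 reduces the result to a single Gaussian process. Section 7 lists open problems.

## 1. Gaussian automorphisms and Poisson suspensions

All measure spaces are standard and $\sigma$-finite, and all transformations are invertible mod 0. Hilbert spaces are separable and, except in Section 6, real. The Koopman operator of $R$ is $U_Rf:=f\circ R^{-1}$. We write $U^{\oplus\infty}$ for the direct sum of countably many copies of $U$, and $R^{\times\infty}$ for the countable Cartesian power of $R$. Spectral notions refer to the complexification. We recall that two orthogonal operators are orthogonally equivalent if and only if their complexifications are unitarily equivalent.

A *white noise* over a Hilbert space $H$ is a linear isometry $W$ from $H$ to the $L^2$-space of a probability measure such that every $W(h)$ is centered Gaussian. Let $U$ be an orthogonal operator in $H$, and let $(Z,\gamma)$ be a probability space generated by a white noise over $H$. We write $W_z(h)$ for the value of $W(h)$ at $z$. The *Gaussian automorphism* $V=G(U)$ of $(Z,\gamma)$ is defined by
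$$W_{Vz}(Uh)=W_z(h).$$
On the functions of zero mean, $U_V$ is equivalent to $\bigoplus_{m\ge1}U^{\odot m}$. Also $G(\bigoplus_iU_i)=\prod_iG(U_i)$. If $U$ has simple spectrum of type $\sigma$ then $G(U)$ is the shift $G_\sigma$ of the real stationary Gaussian process with spectral measure $\sigma$.

If $h$ depends measurably on a parameter, we always take a version of $W_z(h)$ that is jointly measurable and that agrees $\gamma$-a.e. with $W(h)$ for every value of the parameter.

The *Poisson suspension* $T^\bullet$ of $(X,\mu,T)$ is the map $\omega\mapsto T\omega$ on the configurations of the Poisson process of intensity $\mu$. Its $\sigma$-algebra is generated by the numbers $N(E)$ of points in the sets $E\subset X$. We use the marking theorem: if $\gamma$ is a probability and $\mu$ is non-atomic, then a Poisson process of intensity $\gamma\otimes\mu$ is a Poisson process of intensity $\mu$ whose points carry independent marks of law $\gamma$.

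**Lemma 1.1.** *Let $\xi,\xi'$ be jointly Gaussian standard variables with correlation $\rho\ge0$, and let $a\in\mathbb R$. The probability that exactly one of them exceeds $a$ is at most $\sqrt{1-\rho}\le\|\xi-\xi'\|_2$.*

*Proof.* The variables $s=(\xi+\xi')/2$ and $d=(\xi-\xi')/2$ are independent, and the density of $s$ is at most $\pi^{-1/2}$. The event in question implies that $|s-a|\le|d|$. Its probability is thus at most $2\pi^{-1/2}\|d\|_2=\sqrt{2(1-\rho)/\pi}$. $\square$

**Lemma 1.2.** *Let $R$ preserve a probability, let $\mathfrak F$ be an invariant sub-$\sigma$-algebra, and let $U$ be an orthogonal operator in $H$. Suppose that $W$ is a white noise over $H$ conditionally on $\mathfrak F$, and that $W(Uh)\circ R=W(h)$ for all $h$. Then $W$ generates an invariant $\sigma$-algebra which is independent of $\mathfrak F$, and the corresponding factor of $R$ is $G(U)$.*

*Proof.* The conditional law of $W$ given $\mathfrak F$ is constant, which is the independence. The rest is the definition of $G(U)$. $\square$

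## 2. A scale of rigid $(C,F)$-transformations

For $n\ge0$, we let
$$b_n:=2^{12n+2},\qquad q_n:=b_n^{\,n+2},\qquad Q_n:=q_0\cdots q_{n-1},\qquad\delta_n:=2^{-6n}.$$
Then $2\sum_{i\ge n}b_i^{-1}\le\delta_n^2$. Let $K:=\varprojlim\mathbb Z/Q_n\mathbb Z$, a compact group containing $\mathbb Z$. Each $y\in K$ has an expansion $y=\sum_{i\ge0}y_iQ_i$ with digits $0\le y_i<q_i$. We put $[y]_n:=\sum_{i<n}y_iQ_i\in\mathbb Z$.

For $0\le k\le n$, we set
$$B_{k,n}:=\{y\in K\mid y_i<b_i^{\,k+1}\text{ for all }i\ge n\},\qquad B_k:=B_{k,k},\qquad Y_k:=\bigcup_{n\ge k}B_{k,n}.$$
The sets $B_{k,n}$ increase in both indices. In particular,
$$0,1\in B_0\subset B_1\subset\cdots,\qquad Y_k\subset Y_{k+1}\subset\bigcup_mB_m,\qquad B_m\subset B_{j-1,j}\ \text{ if }m<j.$$

Let $\nu_k$ be the measure on $Y_k$ such that $\nu_k(B_k)=1$ and, on each $B_{k,n}$, the digits are independent and uniform in their permitted ranges. It is infinite and $\sigma$-finite. The set $B_{k,n}$ is a tower with levels $\{[y]_n=a\}$, $0\le a<Q_n$, of equal measure, and $S_ky:=y+1$ moves each level but the last onto the next one. Hence $S_k$ is a measure preserving transformation of $(Y_k,\nu_k)$. In the language of [Da], it is the $(C,F)$-transformation with
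$$F_n=\{0,\dots,Q_n-1\},\qquad C_{n+1}=Q_n\cdot\{0,\dots,b_n^{\,k+1}-1\}.$$
The cyclic subspaces generated by the bottom levels of the towers increase and have a dense union. Therefore $S_k$ has simple spectrum.

**Definition 2.1.** Let $P_{k,n}:=B_{k,n}\cap Q_n\mathbb Z$. We call an orthogonal operator $U$ *$k$-rigid* if
$$\lim_{n\to\infty}\ \sup_{t\in P_{k,n}}\|U^th-h\|=0\quad\text{for every }h.$$
A transformation is $k$-rigid if its Koopman operator is.

It suffices to check this property on a total set of vectors. It passes to direct sums, to tensor products and hence to Gaussian automorphisms. It implies rigidity, because $Q_n\in P_{k,n}$.

Let $U$ be $k$-rigid and let $y\in Y_k$. Then $[y]_{n'}-[y]_n\in P_{k,n}$ whenever $n'\ge n$ and $n$ is large. Hence the operators $U^{[y]_n}$ and their inverses converge strongly. We obtain orthogonal operators
$$U^y:=\lim_{n\to\infty}U^{[y]_n},\qquad y\in Y_k.$$
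They depend on $y$ in a Borel way, and $U^{y+1}=UU^y$.

For $j\ge1$, let $\widehat Y_j:=\bigsqcup_{m\ge1}Y_j^m$, endowed with the product measures and the diagonal action of $S_j$. Let $\pi:\widehat Y_j\to Y_j$ be the first coordinate. We put $H_j:=L^2(\widehat Y_j)$ and regard $L^2(Y_j)$ as its first summand. The Koopman operator in $H_j$ is
$$U_j=\bigoplus_{m\ge1}U_{S_j}^{\otimes m}.$$
Let $\sigma_j$ be a symmetric probability of the maximal spectral type of $U_j$.

**Lemma 2.2.**

(i) *If $k<j$ then $U_j$ is $k$-rigid.*

(ii) *If $k<j\le n$ and $y\in B_{k,n}$ then $\|U_j^y1_{B_{j,n}}-1_{B_{j,n}}\|\le\delta_n\|1_{B_{j,n}}\|$.*

(iii) *Let $t_{k,n}:=(b_n^{\,k+1}-1)Q_n\in P_{k,n}$. If $j\le k$ then $U_j^{t_{k,n}}\to0$ weakly as $n\to\infty$.*

(iv) *The measures $\sigma_j$ are continuous, singular and mutually singular.*

*Proof.* Let $k<j\le n$, and put
$$B':=\{y\in B_{j,n}\mid y_i<b_i^{\,j+1}-b_i^{\,j}\text{ for all }i\ge n\}.$$
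If $y\in B'$ and $t$ is an integer in $B_{k,n}$, then $y_i+t_i+1<b_i^{\,j+1}$ for all $i\ge n$. Hence $B'+t\subset B_{j,n}$.

(i) Let $D$ be a level of a tower $B_{j,m}$, where $m\le n$, and let $t\in P_{k,n}$. Adding $t$ does not change the first $n$ digits, so $(D\cap B')+t\subset D$. The proportion of $D$ outside $B'$ is at most $\sum_{i\ge n}b_i^{-1}$. Thus $\|U_j^t1_D-1_D\|\le\delta_n\|1_D\|$. It follows that $S_j$ is $k$-rigid, and hence so is $U_j$.

(ii) The same count gives the inequality for integers $t\in B_{k,n}$. Take $t=[y]_{n'}$ and let $n'\to\infty$.

(iii) Let $y\in B_{j,m}$ and $n\ge\max(m,k)$. Adding $t_{k,n}$ to $y$ causes no carry, and the new $n$-th digit is $y_n+b_n^{\,k+1}-1$. So $y+t_{k,n}\in B_{j,m}$ only if $y_n=0$. The proportion of such $y$ in $B_{j,m}$ tends to $0$. This proves the claim for $U_{S_j}$, and hence for $U_j$.

(iv) Continuity follows from (iii). Singularity follows from rigidity and the Riemann–Lebesgue lemma. If $k<j$ then, along $(t_{k,n})_n$, the powers of $U_k$ tend to $0$ and those of $U_j$ tend to the identity. Hence $\sigma_k\perp\sigma_j$. $\square$

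## 3. A restricted product of Gaussian automorphisms

Let $V_j:=G(U_j)$ act on $(Z_j,\gamma_j)$. We put
$$e_j:=1_{B_j}\in L^2(Y_j)\subset H_j,\qquad A_j:=\{z\in Z_j\mid W_z(e_j)>0\}.$$
Then $\|e_j\|=1$ and $\gamma_j(A_j)=1/2$. By Lemmata 2.2(ii) and 1.1,
$$\|U_j^ye_j-e_j\|\le\delta_j\quad\text{and}\quad\gamma_j(V_j^tA_j\,\triangle\,A_j)\le\delta_j\tag{3-1}$$
for all $y\in B_{j-1,j}$ and all integers $t\in B_{j-1,j}$.

For $0\le k\le m$, we let
$$D_{k,m}:=Z_{k+1}\times\cdots\times Z_m\times\prod_{j>m}A_j,\qquad X_k:=\bigcup_{m\ge k}D_{k,m}.$$
We define a measure $\mu_k$ on $X_k$ by the consistent formulas
$$\mu_k\restriction D_{k,m}:=2^m\,\gamma_{k+1}\otimes\cdots\otimes\gamma_m\otimes\bigotimes_{j>m}\gamma_j(\,\cdot\mid A_j).$$
It is infinite, $\sigma$-finite and non-atomic. For $k<l$, we have
$$(X_k,\mu_k)=(Z_{k+1},\gamma_{k+1})\times\cdots\times(Z_l,\gamma_l)\times(X_l,\mu_l).\tag{3-2}$$
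Let $T_k:=V_{k+1}\times V_{k+2}\times\cdots$. Our base transformation is $(X,\mu,T):=(X_0,\mu_0,T_0)$.

**Proposition 3.1.** *Each $T_k$ is a measure preserving $k$-rigid transformation of $(X_k,\mu_k)$.*

*Proof.* Put $A_j':=A_j\cap V_j^{-1}A_j$. Then $T_k$ maps
$$Z_{k+1}\times\cdots\times Z_m\times\prod_{j>m}A'_j\quad\text{onto}\quad Z_{k+1}\times\cdots\times Z_m\times\prod_{j>m}V_jA'_j$$
and preserves the measure there. By (3-1) with $t=1$ and the Borel–Cantelli lemma, both families of sets exhaust $X_k$ mod 0 as $m\to\infty$. This gives the first claim.

The vectors $\phi\otimes1_{D_{m,m}}$, where $\phi\in L^2(Z_{k+1}\times\cdots\times Z_m)$ and $m>k$, are dense in $L^2(X_k)$. The finite product $V_{k+1}\times\cdots\times V_m$ is $k$-rigid. Next,
$$\mu_m(D_{m,m}\setminus T_m^tD_{m,m})\le2^{m+1}\sum_{j>m}\gamma_j(A_j\setminus V_j^tA_j).\tag{3-3}$$
Let $t\in P_{k,n}$. Then $t\in B_k$, so the $j$-th term is at most $\delta_j$. This term also tends to $0$ as $n\to\infty$, uniformly in $t\in P_{k,n}$, because $V_j$ is $k$-rigid. It remains to apply dominated convergence. $\square$

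By Kolmogorov's zero-one law, applied on each $D_{0,m}$,
$$\text{a function on }X\text{ which factors through every }X_k\text{ is constant a.e.}\tag{3-4}$$

**Proposition 3.2.** *$T$ is ergodic and conservative.*

*Proof.* Let $\phi\in L^\infty(X)$ be invariant, and let $k\ge1$. Take $u\in L^2(Z_1\times\cdots\times Z_k)$ of zero mean and a set $D\subset X_k$ of finite measure. Put $V:=V_1\times\cdots\times V_k$. For every $t\in\mathbb Z$,
$$\int\phi\cdot(u\otimes1_D)\,d\mu=\int\phi\cdot(U_V^tu\otimes1_{T_k^tD})\,d\mu.$$
Let $t=t_{k,n}$ and $n\to\infty$. Then $U_V^tu\to0$ weakly by Lemma 2.2(iii), and $1_{T_k^tD}\to1_D$ in $L^1$ by Proposition 3.1. Hence the integral vanishes. Thus $\phi$ factors through $X_k$ for each $k$, and it is constant by (3-4). Finally, an ergodic invertible transformation of a non-atomic space is conservative. $\square$

**Proposition 3.3.** *$U_T$ is equivalent to $\bigoplus_{k\ge1}U_k^{\oplus\infty}$.*

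*Proof.* By (3-4), $\bigcap_kL^2(X_k)=\{0\}$. Hence
$$L^2(X)=\bigoplus_{k\ge1}L^2_0(Z_k)\otimes L^2(X_k),$$
where $L^2_0$ stands for the functions of zero mean.

We view $H_k\otimes L^2(X_k)$ as the space of $L^2(X_k)$-valued functions on $\widehat Y_k$. The formula
$$(Jf)(\hat y):=U_{T_k}^{\pi(\hat y)}f(\hat y)$$
defines an orthogonal operator with $J(U_k\otimes I)=(U_k\otimes U_{T_k})J$. Thus $U_k\otimes U_{T_k}$ is equivalent to $U_k^{\oplus\infty}$.

The restriction of $U_{V_k}$ to $L_0^2(Z_k)$ contains $U_k$ and is contained in $\bigoplus_{m\ge1}U_k^{\otimes m}$. The latter operator is contained in $U_k^{\oplus\infty}$, by the definition of $U_k$. Therefore the restriction of $U_T$ to $L^2_0(Z_k)\otimes L^2(X_k)$ both contains $U_k^{\oplus\infty}$ and is contained in it. Hence these two operators are equivalent. $\square$

The next proposition is needed only for Corollary 5.3.

**Proposition 3.4.** *The measure preserving systems $(X,c\mu,T)$, $c>0$, are pairwise non-isomorphic.*

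*Proof.* Fix $l\ge1$. Put $Q:=Q_{l+1}$, $A:=A_1\times\cdots\times A_l$ and $V:=V_1\times\cdots\times V_l$.

If $j\le l$ and $y\in B_j$ then $[y]_{l+1}<Q/b_l$. So, unless $t-t'$ lies at distance less than $Q/b_l$ from $Q\mathbb Z$, we have $U_j^te_j\perp U_j^{t'}e_j$ for all $j\le l$. In that case $V^tA$ and $V^{t'}A$ are independent. Hence $Q^{-1}\sum_{0\le t<Q}1_{V^tA}$ has mean $2^{-l}$ and variance at most $2/b_l\le\delta_l^2$.

If $0\le t<Q$ then $t\in B_{j-1,j}$ for all $j>l$. By (3-1) and (3-3), the proportion of $D_{l,l}$ outside $T_l^tD_{l,l}$ is then at most $\delta_l$. Since $D_{0,0}=A\times D_{l,l}$, we obtain
$$\int_{D_{0,l}}\bigg|\frac{2^l}{Q_{l+1}}\sum_{0\le t<Q_{l+1}}1_{T^tD_{0,0}}-1\bigg|\,d\mu\le2\cdot4^l\delta_l\to0.$$
By Hopf's ratio ergodic theorem [Aa], it follows that
$$\frac{2^l}{Q_{l+1}}\sum_{0\le t<Q_{l+1}}f\circ T^{-t}\to\int f\,d\mu$$
locally in measure, for every $f\in L^1(\mu)$. This mode of convergence depends only on the class of $\mu$. So if $\theta$ commutes with $T$ and multiplies $\mu$ by a constant, then $\int f\circ\theta\,d\mu=\int f\,d\mu$, and the constant is $1$. $\square$

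## 4. Splitting off a Gaussian factor

In this section and the next one, we fix $c>0$ and consider the Poisson suspension $T^\bullet$ of $(X,c\mu,T)$. Let $\mathfrak F_k$ be the $\sigma$-algebra generated by the projection of the Poisson configuration to $X_k$. By (3-2), this projection is a Poisson process of intensity $c\mu_k$. The $\sigma$-algebras $\mathfrak F_0\supset\mathfrak F_1\supset\cdots$ are invariant, and $\mathfrak F_0$ is the entire $\sigma$-algebra.

Fix $l\ge1$, and denote by $\omega$ the projected configuration in $X_l$. We are going to order its points. For $x=(z_j)_{j>l}\in X_l$ and $y\in Y_l$, we let
$$\begin{aligned}
\xi_j(x,y)&:=W_{z_j}(U_j^ye_j),\qquad j>l,\\
L(x,y)&:=\sup\big(\{0\}\cup\{j>l\mid\xi_j(x,y)\le0\}\big),\\
I(x,y)&:=L(x,y)+\Psi(\xi_{l+1}(x,y)),
\end{aligned}$$
where $\Psi:\mathbb R\to(0,1)$ is a fixed increasing homeomorphism. Since $U_j^{y+1}=U_jU_j^y$, we have for each $y\in Y_l$,
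$$I(T_lx,y+1)=I(x,y)\quad\text{at a.e. }x.\tag{4-1}$$

**Lemma 4.2.**

(i) *For each $y\in Y_l$, the points of almost every $\omega$ can be listed in a unique way as $x_1(\omega,y),x_2(\omega,y),\dots$ so that $I(\cdot,y)$ strictly increases along the list. Moreover, $x_r(T_l\omega,y+1)=T_lx_r(\omega,y)$ almost surely.*

(ii) *Let $N_l:=\#(\omega\cap D_{l,l})$. Then $\omega\cap D_{l,l}=\{x_r(\omega,0)\mid r\le N_l\}$. For each $y\in B_l$,*
$$\mathbb P\big(x_r(\omega,y)\ne x_r(\omega,0)\text{ for some }r\le N_l\big)\le(c+c^2)\,2^{-4l}.$$

*Proof.* Let $m\ge l$ and $y\in Y_l\cap B_m$. For $j>m$, let $E_j$ be the set of $x\in D_{l,j}$ such that exactly one of $\xi_j(x,y)$ and $\xi_j(x,0)$ is positive. By (3-1) and Lemma 1.1, $\mu_l(E_j)\le2^j\delta_j$.

We note that $D_{l,m}=\{L(\cdot,0)\le m\}$. If $x\in D_{l,m}$ and $L(x,y)>m$, then $x\in E_j$ for some $j>m$. If $x\notin D_{l,m}$ and $L(x,y)\le m$, then $x\in E_j$ for $j=L(x,0)$. Hence
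$$\mu_l\big(\{L(\cdot,y)\le m\}\,\triangle\,D_{l,m}\big)\le\sum_{j>m}2^j\delta_j\le2^{-5m}.\tag{4-2}$$

(i) Each $y\in Y_l$ lies in $B_m$ for all large $m$. So (4-2) shows that $I(\cdot,y)$ is finite a.e. and that its sublevel sets have finite measure. Its level sets are null, because $\xi_{l+1}(\cdot,y)$ is a standard Gaussian function of $z_{l+1}$. Thus the values of $I(\cdot,y)$ on $\omega$ are almost surely distinct, and they form an infinite locally finite subset of $[0,\infty)$. The equivariance follows from (4-1).

(ii) The first claim holds since $D_{l,l}=\{I(\cdot,0)<1\}$. The first $N_l$ places of the two lists can differ in only two ways.

The first is that $\omega$ meets $\{L(\cdot,y)=0\}\triangle D_{l,l}$. By (4-2) with $m=l$, this has probability at most $c\,2^{-5l}$.

The second is that two points $x,x'\in\omega\cap D_{l,l}$ are ordered differently by $\xi_{l+1}(\cdot,y)$ and by $\xi_{l+1}(\cdot,0)$. On $D_{l,l+1}\times D_{l,l+1}$, apply Lemma 1.1 to the variables
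$$\frac{\xi_{l+1}(x,y)-\xi_{l+1}(x',y)}{\sqrt2}\quad\text{and}\quad\frac{\xi_{l+1}(x,0)-\xi_{l+1}(x',0)}{\sqrt2}.$$
We see that the expected number of such pairs is at most $c^24^{l+1}\delta_{l+1}\le c^22^{-4l}$. $\square$

Now let $0\le k<l$. We put
$$\widehat Y:=\widehat Y_{k+1}\sqcup\cdots\sqcup\widehat Y_l,\qquad H:=L^2(\widehat Y),\qquad U:=U_{k+1}\oplus\cdots\oplus U_l.$$
Since $Y_j\subset Y_l$ for $j\le l$, the map $\pi$ sends $\widehat Y$ into $Y_l$. By (3-2), $\mathfrak F_k$ is generated by $\omega$ and by the marks $z(x)\in Z_{k+1}\times\cdots\times Z_l$ of the points $x\in\omega$. Given $\omega$, these marks are independent white noises over $H$. For $r\in\mathbb N$ and $h\in H$, we set
$$W^{(r)}(h):=\sum_{x\in\omega}W_{z(x)}\big(h\cdot1_{\{\hat y\,\mid\,x_r(\omega,\pi(\hat y))=x\}}\big).\tag{4-3}$$
Given $\omega$, the terms are independent and their variances add up to $\|h\|^2$. Let $\mathfrak G_{k,l}$ be the $\sigma$-algebra generated by all the variables (4-3).

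**Proposition 4.3.** *The $\sigma$-algebra $\mathfrak G_{k,l}$ is invariant and independent of $\mathfrak F_l$, and $\mathfrak G_{k,l}\vee\mathfrak F_l=\mathfrak F_k$. The corresponding factor of $T^\bullet$ is $G(U^{\oplus\infty})$.*

*Proof.* Given $\omega$, the marks together form a white noise over $L^2(\omega\times\widehat Y)$, where $\omega$ carries the counting measure. By Lemma 4.2(i) and Fubini's theorem, for a.e. $\omega$ the map
$$\mathbb N\times\widehat Y\ni(r,\hat y)\mapsto\big(x_r(\omega,\pi(\hat y)),\hat y\big)\in\omega\times\widehat Y$$
is an isomorphism of measure spaces. Formula (4-3) pulls the white noise back by this isomorphism. Hence, conditionally on $\mathfrak F_l$, the family $(W^{(r)})_{r\ge1}$ is a white noise over $L^2(\mathbb N\times\widehat Y)$. Together with $\omega$, it determines the marks:
$$W_{z(x)}(h)=\sum_{r\ge1}W^{(r)}\big(h\cdot1_{\{\hat y\,\mid\,x_r(\omega,\pi(\hat y))=x\}}\big).$$
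Thus $\mathfrak G_{k,l}\vee\mathfrak F_l=\mathfrak F_k$.

The transformation $T^\bullet$ replaces a point $x$ with mark $z$ by the point $T_lx$ with mark $G(U)z$. By Lemma 4.2(i),
$$(Uh)\cdot1_{\{x_r(T_l\omega,\pi(\cdot))=T_lx\}}=U\big(h\cdot1_{\{x_r(\omega,\pi(\cdot))=x\}}\big).$$
Hence $W^{(r)}(Uh)\circ T^\bullet=W^{(r)}(h)$, and Lemma 1.2 applies. $\square$

## 5. The Poisson suspension is Gaussian

Independent complements in a decreasing filtration need not generate it, even if the filtration has trivial intersection [Ve]. We therefore need the following approximation.

**Proposition 5.1.** *For each $k\ge0$ and each $A\in\mathfrak F_k$,*
$$\lim_{l\to\infty}\ \inf_{A'\in\mathfrak G_{k,l}}\mathbb P(A\triangle A')=0.$$

*Proof.* The events $A$ with this property form a $\sigma$-algebra. Consider the sets
$$E=D_{k,m}\cap\{W(h_1)>a_1,\dots,W(h_s)>a_s\}\subset X_k,$$
where $m>k$, $s\ge0$, and each $h_i$ is a unit vector in one of $H_{k+1},\dots,H_m$ that is supported in $\pi^{-1}(B_{m'})$ for some $m'$. This family is closed under intersections, contains every $D_{k,m}$ and generates the $\sigma$-algebra of $X_k$. So the counts $N(E)$ generate $\mathfrak F_k$. It suffices to fix such an $E$ and find $\mathfrak G_{k,l}$-measurable variables that equal $N(E)$ with probability tending to $1$.

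For large $l$, we have $E=E_l\times D_{l,l}$. Here the set of marks $E_l$ is defined by the $s$ inequalities above and by $W(e_j)>0$, $m<j\le l$. Thus $E_l$ has probability at most $2^{m-l}$. It is defined by at most $s+l$ inequalities $W(h)>a$, in each of which $h$ is a unit vector supported in $\pi^{-1}(B_l)$. We write $W^{(r)}\in E_l$ if $W^{(r)}$ satisfies all of them. By Lemma 4.2(ii),
$$N(E)=\#\{r\le N_l\mid z(x_r(\omega,0))\in E_l\}.$$

(A) We first replace the marks with the noises $W^{(r)}$. Consider one of the inequalities $W(h)>a$, and let
$$p(\omega):=\int_{\widehat Y}h(\hat y)^2\,1_{\{x_r(\omega,\pi(\hat y))\ne x_r(\omega,0)\text{ for some }r\le N_l\}}\,d\hat y.$$
By Lemma 4.2(ii), $\mathbb Ep\le(c+c^2)2^{-4l}$. Fix $\omega$ and $r\le N_l$. The variables $W_{z(x_r(\omega,0))}(h)$ and $W^{(r)}(h)$ are then jointly Gaussian and standard. By (4-3), their correlation is at least $1-p(\omega)\ge0$.

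By Lemma 1.1, the probability that $a$ separates these two variables for some $r\le N_l$ is at most
$$\mathbb E(N_l\sqrt p)\le(\mathbb EN_l^2)^{1/2}(\mathbb Ep)^{1/2}=O(2^{-l}),$$
because $N_l$ is Poisson with mean $c2^l$. The implied constant depends only on $c$. Summing over the inequalities, we obtain that
$$N(E)=\#\{r\le N_l\mid W^{(r)}\in E_l\}\tag{5-1}$$
outside an event of probability $O((s+l)2^{-l})$.

(B) We now replace $N_l$ with the constant $n_l:=\lfloor c2^l\rfloor$. The variable
$$\#\{r\le n_l\mid W^{(r)}\in E_l\}$$
is $\mathfrak G_{k,l}$-measurable. Since $N_l$ is independent of $\mathfrak G_{k,l}$, this variable differs from the right-hand side of (5-1) with probability at most
$$2^{m-l}\,\mathbb E|N_l-n_l|=O(2^{m-l/2}).$$
Both error terms tend to $0$ as $l\to\infty$. $\square$

We can now prove the main result.

**Theorem 5.2.** *The transformation $T$ is ergodic, conservative and rigid. For each $c>0$, the Poisson suspension of $(X,c\mu,T)$ is isomorphic to*
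$$G(U_T)\cong\prod_{k\ge1}G_{\sigma_k}^{\times\infty}.$$
*This automorphism is weakly mixing, rigid and of zero entropy.*

*Proof.* The first sentence is contained in Propositions 3.1 and 3.2.

Fix a dense sequence of events in $\mathfrak F_0$. We choose $0=k_0<k_1<\cdots$ inductively. Suppose that $k_0,\dots,k_i$ have been chosen, and put
$$\mathfrak H_i:=\mathfrak G_{k_0,k_1}\vee\cdots\vee\mathfrak G_{k_{i-1},k_i}.$$
By Proposition 4.3, $\mathfrak H_i\vee\mathfrak F_{k_i}=\mathfrak F_0$. So each event can be approximated by finite unions of sets $A\cap A'$ with $A\in\mathfrak H_i$ and $A'\in\mathfrak F_{k_i}$. By Proposition 5.1, there is $k_{i+1}>k_i$ such that each of the first $i+1$ events of our sequence lies within $2^{-i}$ of an event from $\mathfrak H_i\vee\mathfrak G_{k_i,k_{i+1}}$.

The invariant $\sigma$-algebras $\mathfrak G_{k_i,k_{i+1}}$, $i\ge0$, then generate $\mathfrak F_0$. They are jointly independent, because $\mathfrak G_{k_i,k_{i+1}}$ is independent of $\mathfrak F_{k_{i+1}}$, which contains all the later ones. By Propositions 4.3 and 3.3,
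$$T^\bullet\cong\prod_{k\ge1}G(U_k^{\oplus\infty})\cong G(U_T).$$
The operator $U_k^{\oplus\infty}$ has type $\sigma_k$ and uniform infinite multiplicity, so $G(U_k^{\oplus\infty})\cong G_{\sigma_k}^{\times\infty}$.

Weak mixing follows from the continuity of the $\sigma_k$. Every $U_k$ is $0$-rigid, so $(T^\bullet)^{Q_n}\to\mathrm{Id}$. A rigid automorphism has zero entropy. $\square$

**Corollary 5.3.** *There is a continuum of pairwise non-isomorphic ergodic infinite measure preserving systems whose Poisson suspensions have zero entropy and are mutually isomorphic. The same automorphism is also the Poisson suspension of a non-ergodic transformation.*

*Proof.* The first claim follows from Proposition 3.4 and Theorem 5.2. That theorem also shows that $T^\bullet\cong T^\bullet\times T^\bullet$. The latter is the suspension of the disjoint union of two copies of $T$. $\square$

## 6. Reduction to a single Gaussian process

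The Gaussian automorphism in Theorem 5.2 is generated by infinitely many processes. We now show that each member of the scale absorbs the multiplicity of the preceding one. We use the following fact [Ta, Chapter V].

*If a von Neumann algebra has no non-zero finite normal trace then it is properly infinite. In that case it contains isometries $s_1,s_2,\dots$ with $\sum_is_is_i^*=1$.*

**Proposition 6.1.** *For each $k\ge1$, we have $G_{\sigma_k}^{\times\infty}\times G_{\sigma_{k+1}}\cong G_{\sigma_k}\times G_{\sigma_{k+1}}$.*

*Proof.* Let $V:=G(U_{S_{k+1}})$ act on $(Z,\gamma)$. The operator $U_{S_{k+1}}$ has simple spectrum, and its type is absolutely continuous with respect to $\sigma_{k+1}$. Hence $V$ is a direct factor of $G_{\sigma_{k+1}}$. It is enough to show that
$$V\times G_{\sigma_k}\cong V\times G_{\sigma_k}^{\times\infty}.$$

In this proof we complexify $H_k$ and $L^2(Y_{k+1})$, and we extend the white noise on $Z$ by complex linearity. Write $U:=U_k$, and let $\mathbb T_+$ be the open upper half-circle. Choose a cyclic subspace $\mathcal E\subset H_k$ of spectral type $\sigma_k\restriction\mathbb T_+$. Regarded as an orthogonal operator in the underlying real space, $U\restriction\mathcal E$ has simple spectrum of type $\sigma_k$. Its Gaussian automorphism is therefore $G_{\sigma_k}$.

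Let $\mathcal M$ consist of the bounded measurable fields $a=(a(z))_{z\in Z}$ of complex linear operators in $\mathcal E$ such that
$$a(Vz)=Ua(z)U^{-1}\quad\text{at a.e. }z.\tag{6-1}$$
These are the decomposable operators in $L^2(Z;\mathcal E)$ that commute with $U_V\otimes U$. Hence $\mathcal M$ is a von Neumann algebra. It contains the spectral projections $P(\Delta)$ of $U\restriction\mathcal E$ as constant fields.

(A) *Every finite normal trace $\tau$ on $\mathcal M$ is zero.*

The formula $\kappa(\Delta):=\tau(P(\Delta))$ defines a finite measure $\kappa\ll\sigma_k$ on $\mathbb T_+$. We will show that $\kappa$ is a multiple of Lebesgue measure.

Let $\chi$ be a character of $K$, put $\lambda:=\overline{\chi(1)}$, and let $M$ be the multiplication by $\chi\circ\pi$ in $H_k$. Then $UM=\lambda MU$. So $M$ rotates the spectrum of $U$ by $\lambda$, and $\sigma_k$ is quasi-invariant under this rotation. Let $\Delta$ be an arc such that $\Delta$ and $\lambda\Delta$ lie in $\mathbb T_+$. The cyclic subspaces $MP(\Delta)\mathcal E$ and $P(\lambda\Delta)\mathcal E$ have the same spectral type. Hence there is a partial isometry $v$ in $H_k$ which commutes with $U$ and has the first subspace as its initial space and the second as its final space.

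Next we approximate $M$, up to scalars, by fields that satisfy (6-1). For $n>k$, let
$$h_n:=\overline\chi\,1_{B_{k+1,n}}/\|1_{B_{k+1,n}}\|\in L^2(Y_{k+1}).$$
For every $f\in L^2(Y_{k+1})$, we have $U_{k+1}^y(\overline\chi f)=\chi(y)\,\overline\chi\,U_{k+1}^yf$. This is clear for integers $y$, and it follows for $y\in Y_k$ by passing to the limit. By Lemma 2.2(ii),
$$\|U_{k+1}^yh_n-\chi(y)h_n\|\to0\quad\text{for each }y\in Y_k.\tag{6-2}$$
Write $\operatorname{ph}w:=w/|w|$, and set
$$u_n(z,\hat y):=\operatorname{ph}W_z\big(U_{k+1}^{\pi(\hat y)}h_n\big),\qquad c_n(z):=\operatorname{ph}W_z(h_n).$$
The function $u_n$ is invariant under the product transformation of $Z\times\widehat Y_k$. Therefore the operators $u_n(z)$ of multiplication by $u_n(z,\cdot)$ in $H_k$ satisfy (6-1).

The real part or the imaginary part of $W(h_n)$ has variance at least $1/2$. So $\gamma(|W(h_n)|<\epsilon)\le2\epsilon$ for all $n$ and $\epsilon>0$. With (6-2), this shows that $\overline{c_n}\,u_n(\cdot,\hat y)\to\chi(\pi(\hat y))$ in probability for each $\hat y$. By dominated convergence, the unitaries $\overline{c_n}u_n$ tend strongly to $M$ in $L^2(Z;H_k)$.

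Now put $w_n:=v\,u_nP(\Delta)\in\mathcal M$. Then $w_n^*w_n\le P(\Delta)$. The scalars $c_n(z)$ cancel under conjugation, so
$$w_nw_n^*=v\,u_nP(\Delta)u_n^*v^*\to vMP(\Delta)M^*v^*=P(\lambda\Delta)$$
strongly. Hence
$$\kappa(\lambda\Delta)=\lim_n\tau(w_nw_n^*)=\lim_n\tau(w_n^*w_n)\le\kappa(\Delta).$$
Replacing $\chi$ with $\overline\chi$ gives the opposite inequality. The numbers $\lambda$ range over all roots of unity of orders $Q_n$, $n\ge1$, which are dense in the circle. Since $\kappa$ is continuous, it is a multiple of Lebesgue measure on $\mathbb T_+$. But $\sigma_k$ is singular. Hence $\tau(1)=\kappa(\mathbb T_+)=0$.

(B) By (A), there are isometries $s_i\in\mathcal M$ with $\sum_is_is_i^*=1$. For a.e. $z$, the formula
$$\Theta(z)(f_1,f_2,\dots):=\sum_is_i(z)f_i$$
defines a unitary operator from $\mathcal E^{\oplus\infty}$ onto $\mathcal E$. By (6-1), $\Theta(Vz)U^{\oplus\infty}=U\Theta(z)$.

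Let $W'$ be the white noise over the real space $\mathcal E$ that generates $G_{\sigma_k}$. On the space of $V\times G_{\sigma_k}$, we put
$$W''(f):=W'(\Theta(z)f),\qquad f\in\mathcal E^{\oplus\infty}.$$
Given $z$, this is a white noise. It is equivariant with respect to $U^{\oplus\infty}$, and together with $z$ it determines $W'$. Lemma 1.2 now yields $V\times G_{\sigma_k}\cong V\times G_{\sigma_k}^{\times\infty}$. $\square$

**Theorem 6.2.** *Let $\sigma:=\sum_{k\ge1}2^{-k}\sigma_k$. Then $\sigma$ is a continuous singular measure of the maximal spectral type of $T$, and*
$$T^\bullet\cong G(U_T)\cong G_\sigma^{\times\infty}\cong G_\sigma.$$

*Proof.* The first claim follows from Lemma 2.2(iv) and Proposition 3.3. Since the $\sigma_k$ are mutually singular, $G_\sigma\cong\prod_kG_{\sigma_k}$. So Theorem 5.2 gives the first two isomorphisms.

To obtain the last one, group the factors of $\prod_kG_{\sigma_k}^{\times\infty}$ into the pairs $(1,2),(3,4),\dots$. Apply Proposition 6.1 in each pair, using one copy of the automorphism with even index. We obtain
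$$G_{\sigma_1}\times G_{\sigma_2}^{\times\infty}\times G_{\sigma_3}\times G_{\sigma_4}^{\times\infty}\times\cdots.$$
Now apply Proposition 6.1 to the pairs $(2,3),(4,5),\dots$. The result is $\prod_kG_{\sigma_k}\cong G_\sigma$. $\square$

## 7. Open problems and final remarks

1. Rigidity is essential in our argument, since it allows the points of $Y_l$ to act on $X_l$. Can a *mixing* Poisson suspension of zero entropy be Gaussian? Or is every mildly mixing Poisson suspension disjoint from all Gaussian automorphisms of zero entropy?

2. For which singular measures $\sigma$ is $G_\sigma$ isomorphic to a Poisson suspension? For which is it a factor of one? Symmetrized Kronecker measures are excluded by [Ro].

3. Our base $T$ has infinite spectral multiplicity and an infinite decreasing chain of $\sigma$-finite factors. Can the Poisson suspension of a rank-one transformation be Gaussian?

4. The ergodic bases in Corollary 5.3 differ only by the normalization of the measure. Can two ergodic bases with isomorphic zero entropy suspensions be non-isomorphic even as nonsingular transformations?

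5. For $\mathbb Z^2$-actions the problem is much easier. Let $\mathbb Z^2$ act on $\mathbb R$ by the translations by $1$ and $\sqrt2$. The two suspensions are rigid, and they are restrictions of Bernoulli flows of infinite entropy. Hence they are isomorphic [Or]. There is no such shortcut for a single transformation, because a locally compact monothetic group is either compact or isomorphic to $\mathbb Z$. Which countable amenable groups have a free ergodic zero entropy action that is both Poisson and Gaussian?
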